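\documentclass[11pt]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Half}{\mathbb H}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\KK}{\mathbb K}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\F}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\WW}{\mathcal W}
\newcommand{\eps}{\epsilon}
\newcommand{\di}{\,d}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\area}{area}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[The Green's functions for SLE$_4$ and CLE$_4$]{The multi-point Green's functions for SLE$_4$ and CLE$_4$}
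\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n$ we compute the $n$-point interior Green's function of nested CLE$_4$, with or without a chordal SLE$_4$, when each way of joining the points is weighted by traces of products of traceless $2\times2$ matrices. The answer is a single determinant, the correlation function of the $SU(2)$ Wess-Zumino-Witten model at level one. We also identify the ensemble conditioned to go through the points: once alternate arcs are reversed, its height function is a Gaussian free field with vortices.
\end{abstract}

\subjclass[2020]{60J67, 60G60, 81T40}

\maketitle

\section{Introduction}

The Schramm-Loewner evolution SLE$_\kappa$~\cite{Sch00} and the conformal loop ensemble CLE$_\kappa$~\cite{She09,SW} are the conformally invariant models for one interface, and for the collection of all interfaces, in a critical planar lattice model. When $\kappa=4$ they are level lines of the Gaussian free field (GFF)~\cite{SS,ASW}. This is the value associated with double dimers and with the loop $O(2)$ model.

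For $\kappa<8$ these curves carry a natural length, namely their Minkowski content~\cite{LS,LR}. The densities of its moments are the Green's functions, which measure the probability of passing near $n$ given interior points. For chordal SLE they exist for every $n$~\cite{LW,RZ}, but few of them have been computed. The chordal one-point function goes back to Rohde and Schramm~\cite{RS}. Alberts, Kozdron and Lawler~\cite{AKL} constructed the radial one-point function and obtained a closed form for the single value $\kappa=4$, where in the unit disk it is
\begin{equation}\label{akl}
(1-|z|^2)^{1/2}\,|z|^{-1/2}\,|1-z|^{-1}.
\end{equation}
More recent exact results for loop ensembles include three-point functions on the sphere~\cite{ACJ} and two-point functions in the disk~\cite{AL,JSWu}.

This paper concerns $\kappa=4$ and arbitrary $n$. In the Coulomb gas picture of~\cite{Nie,DSZ}, forcing a loop through a point creates a vortex of the height function, and vortices interact like electric charges. Formula~\eqref{akl} has this shape. We prove that the picture is exact for natural length. Let $\mu_\ell$ be the suitably normalized natural length of a loop $\ell$ of nested CLE$_4$ in the upper half plane $\Half$, and let $q_1,\dots,q_n$ be signs with sum zero. One case of our theorem reads
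\begin{multline}\label{plasma}
\E\Bigg[\sum_{\ell_1,\dots,\ell_n}2^{-\#\{\ell_1,\dots,\ell_n\}}\,
1\{\text{the signs alternate along each loop}\}\prod_j\mu_{\ell_j}(dz_j)\Bigg]\\
=\prod_j(2\Im z_j)^{1/2}\prod_{i<j}\big(|z_i-z_j|\,|z_i-\bar z_j|\big)^{q_iq_j}\di z_1\cdots dz_n ,
\end{multline}
where $z_j$ carries the sign $q_j$ and $dz$ is area measure. The right side is the Boltzmann weight of the two-component plasma with Neumann boundary conditions.

We prove more in two directions. First, we identify the conditioned ensemble itself, by showing that its height function is a GFF with a vortex at each $z_j$. Second, we replace the signs by arbitrary traceless $2\times2$ matrices, multiplied in order along the curves. The Green's function is then a determinant, which is the correlation function of the basic field of the $SU(2)$ Wess-Zumino-Witten (WZW) model at level one~\cite{KZ}. Both statements also hold in the presence of a chordal SLE$_4$. The formulas give weighted sums over the ways of joining the points. They do not in general isolate a single way, and we do not treat the radial curve.

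Several ideas in the proof come from earlier work. Products like the one in~\eqref{plasma} are known to give local martingales for SLE~\cite{Dub09,KM}; the difficulty is to find out what they count. Level lines of the GFF with other insertions are studied in~\cite{KPS,LLW}. Weighting loops by $SL_2$ traces is due to Kenyon~\cite{Ken} and Dub\'edat~\cite{Dub19}, whose observables depend only on the homotopy classes of the loops. The use of imaginary chaos to measure level sets is due to Schoug, Sep\'ulveda and Viklund~\cite{SSV}. Alcalde L\'opez and Sep\'ulveda~\cite{AS} decomposed $\sin(\alpha h)$ into signed measures for $\alpha<1$ and anticipated a decomposition at $\alpha=1$. We need one, and prove it as Proposition~\ref{sine}.

The paper is organized as follows. Section~2.1 recalls the Green's function and natural length of chordal SLE$_4$, and Section~2.2 defines the Green's functions for CLE$_4$ and gives the determinant formula. Section~3 establishes the properties of the Coulomb gas weights that we use. In Section~4 we define the ensemble conditioned to go through $n$ points and state the main result, Theorem~\ref{main}. Section~5 contains the proof.

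\section{The Green's functions for SLE$_4$ and CLE$_4$}

\subsection{Chordal SLE$_4$ Green's function}

For a simply connected domain $D\ne\C$, let $r_D(z)$ be the conformal radius and $C_D(z,w)$ the Dirichlet Green's function of the Laplacian, normalized by
\[
r_\Half(z)=2\Im z,\qquad C_\Half(z,w)=\log\frac{|z-\bar w|}{|z-w|}.
\]
If an open set has several components, $r$ and $C$ are computed in each component, and $C=0$ between different components. All our statements are conformally covariant, so we write formulas in $\Half$ and assume that $D$ is bounded whenever this is convenient.

Chordal SLE$_4$ from $0$ to $\infty$ in $\Half$ is the simple curve $\gamma$ given by
\begin{equation}\label{loewner}
\partial_tg_t(z)=\frac1{2Z_t(z)},\qquad Z_t(z)=g_t(z)-U_t,
\end{equation}
where $U_t=-B_t$ and $B$ is a standard Brownian motion. We write $\gamma_t=\gamma[0,t]$. For SLE$_4$ in $D$ from $a$ to $b$, the two boundary arcs are called left and right as seen from the curve. Let $\phi$ be the bounded harmonic function equal to $0$ on the left arc and $\pi$ on the right arc. We normalize the Green's function as
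\[
G_D(z)=2\,r_D(z)^{-1/2}\sin\phi(z).
\]
In $\Half$, from $0$ to $\infty$, this is $(2\Im z)^{1/2}/|z|$. The process $G_t(z)=G_{D\setminus\gamma_t}(z)$ is a local martingale. We use two known facts.

\begin{itemize}
\item[(L1)] A constant multiple $\mu_\gamma$ of the $3/2$-dimensional Minkowski content of $\gamma$ is a nonatomic, conformally covariant measure with $\E[\mu_\gamma(dz)]=G_D(z)\di z$~\cite{LR}. We call it the natural length.
\item[(L2)] We have $\Pr(d\gamma)\,\mu_\gamma(dz)=G_D(z)\di z\;\Pr^*_z(d\gamma)$~\cite{Zhan}. Under $\Pr_z^*$ the curve is tilted by $G_t(z)$ until it reaches $z$, which it does continuously and in finite time~\cite{Law}. It then continues as chordal SLE$_4$ in the slit domain.
\end{itemize}

\subsection{CLE$_4$ Green's functions}

A {\em marked domain} is a domain $D$, with or without two boundary prime ends $a,b$. Without them, its {\em configuration} $\Gamma$ is a nested CLE$_4$ in $D$, and the whole boundary counts as the left arc. With them, $\Gamma$ consists of an SLE$_4$ from $a$ to $b$, called the {\em chord}, and conditionally independent nested CLE$_4$ on its two sides. The curves of $\Gamma$ are simple and disjoint. Each loop is locally an SLE$_4$ curve (see Section~4), so it has a nonatomic natural length $\mu_\ell$, defined with the same constant as in (L1).

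We give each curve a {\em reference direction}. The chord runs from $a$ to $b$. A loop runs clockwise if an even number of curves separate it from the left arc, and counterclockwise otherwise.

Let $A_1,\dots,A_n$ be traceless $2\times2$ matrices. Given distinct points $z_j$ on curves $\ell_j\in\Gamma$, let $A_\ell$ be the product of those $A_j$ with $\ell_j=\ell$, taken in the reference direction of $\ell$. An empty product is the identity. The {\em $n$-point Green's function} is the density, on $n$-tuples of distinct points, of
\begin{equation}\label{defG}
\GG(A_1,\dots,A_n;dz)=\E\Bigg[\sum_{\ell_1,\dots,\ell_n\in\Gamma}A_\gamma\prod_{\text{loops }\ell}\tfrac12\Tr A_\ell\;\prod_{j=1}^n\mu_{\ell_j}(dz_j)\Bigg].
\end{equation}
The factor $A_\gamma$ is omitted if there is no chord. If there is one, $\GG$ is a matrix, with rows and columns indexed by $+,-$. Terms in which a loop carries exactly one point vanish, and we will see that the remaining sum converges absolutely.

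Here is the formula. Let $D=\Half$, with $a<b$ real if there is a chord. Write $x_1,\dots,x_{2N}$ for the list
\begin{equation}\label{list}
z_1,\bar z_1,\dots,z_n,\bar z_n,\quad\text{followed by $a,b$ if there is a chord},
\end{equation}
and put $\Delta=\prod_{k<l}|x_k-x_l|$. For $\xi=(\xi_+,\xi_-)\in\C^2$ let
\[
A(\xi)=\begin{pmatrix}\xi_+\xi_-&-\xi_+^2\\ \xi_-^2&-\xi_+\xi_-\end{pmatrix},
\]
and suppose that $A_j=A(\xi^j)$. Attach a vector $\zeta_k$ to each $x_k$ as follows. Both $z_j$ and $\bar z_j$ receive $\xi^j$. Given a row vector $\alpha$ and a column vector $\beta$, the point $a$ receives $(\alpha_-,-\alpha_+)$ and $b$ receives $(\beta_+,\beta_-)$. Let $M$ be the $2N\times2N$ matrix whose $k$th row is $(\zeta_k,x_k\zeta_k,\dots,x_k^{N-1}\zeta_k)$. Without and with a chord, respectively, set
\begin{equation}\label{det}
\WW=(-i)^n\,\frac{\det M}{\Delta^{1/2}},\qquad\qquad
\alpha\WW\beta=(-i)^n\,(b-a)^{1/2}\,\frac{\det M}{\Delta^{1/2}}.
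\end{equation}
These expressions are quadratic in each $\xi^j$, so they extend uniquely to multilinear functions $\WW(A_1,\dots,A_n;z)$ of traceless matrices. In other domains $\WW$ is defined by conformal covariance, with a factor $|f'(z_j)|^{1/2}$ at each point. Theorem~\ref{main} states that
\[
\GG(A_1,\dots,A_n;dz)=\WW(A_1,\dots,A_n;z)\di z .
\]

Up to a phase, $\Delta^{-1/2}\det M$ is the $SU(2)$ level one conformal block of spin $1/2$ fields at the points~\eqref{list}, with each pair $z_j,\bar z_j$ projected onto spin $1$. By the method of images, $\WW$ is therefore the correlation function of the traceless part of the WZW field. The proof does not use this interpretation.

We record two special cases, both obtained from Lemma~\ref{expand} with one sign of each kind. For nested CLE$_4$,
\[
\E\sum_\ell\mu_\ell(dz)\,\mu_\ell(dw)=\frac{4\sinh C_D(z,w)}{\sqrt{r_D(z)\,r_D(w)}}\di z\di w .
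\]
For chordal SLE$_4$ from $0$ to $\infty$, let $G(z,w)$ be the density of $\E[\mu_\gamma(dz)\mu_\gamma(dw);\,z\text{ precedes }w]$. The loops cancel when the two choices of signs are subtracted, which leaves
\[
G(z,w)-G(w,z)=\frac{2\sqrt{\Im z\,\Im w}}{|z-w|\,|z-\bar w|}\left(\frac{|w|}{|z|}-\frac{|z|}{|w|}\right).
\]
Thus SLE$_4$ conditioned to go through two points is more likely to visit first the point of smaller modulus, whatever their arguments.

\section{The Coulomb gas weights in $\Half$}

A {\em mark} is a point $z_j$ with a charge $q_j\in\{\pm1\}$. We call it a sink if $q_j=1$ and a source if $q_j=-1$. A set of marks is {\em neutral} if its charges sum to zero. If there is a chord, the marked domain also specifies a charge $q_a\in\{\pm1\}$, and we put $q_b=-q_a-2\sum q_j$. The charges are {\em admissible} if $q_b=\pm1$ or, when there is no chord, if the marks are neutral.

Give $\bar z_j$ the same charge as $z_j$, so that each point $x$ of the list~\eqref{list} has a charge $q(x)$. For admissible charges define
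\begin{equation}\label{defW}
W=|b-a|^{1/2}\prod_{k<l}|x_k-x_l|^{q(x_k)q(x_l)/2},\qquad m(w)=\sum_kq(x_k)\arg(w-x_k),
\end{equation}
omitting $|b-a|^{1/2}$ if there is no chord. Otherwise set $W=0$. The total charge of the list is zero, so $W$ is M\"obius covariant with exponent $1/2$ at each mark. It is therefore defined in every marked domain. The function $m$ is harmonic and increases by $2\pi q_j$ along a counterclockwise circuit around $z_j$. We transport it as a function, and normalize it to vanish on the left arc.

Without a chord, $W$ is the density in~\eqref{plasma}. With a chord from $0$ to $\infty$,
\begin{equation}\label{Winfty}
\begin{split}
W&=\prod_j(2\Im z_j)^{1/2}|z_j|^{q_aq_j}\prod_{i<j}\big(|z_i-z_j|\,|z_i-\bar z_j|\big)^{q_iq_j},\\
m(w)&=q_a(\arg w-\pi)+u(w),
\end{split}
\end{equation}
where
\[
u(w)=\sum_jq_j\big[\arg(w-z_j)+\arg(w-\bar z_j)\big].
\]
We call $u$ the vortex part of $m$. It vanishes on the real line.

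For an open set $V$ with simply connected components and no chord, let $W_V$ be the product of the weights of the components. For neutral marks let $W_\C=\prod_{i<j}|z_i-z_j|^{q_iq_j}$.

\begin{lemma}\label{mono}
If $V'\subset V$ and $V'$ contains the marks, then $W_{V'}\le W_V\le W_\C$. In particular,
\begin{equation}\label{sinh}
2\sinh C_V(z,w)\le\frac{\sqrt{r_V(z)\,r_V(w)}}{|z-w|}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\nu$ spread the charge $q_j$ uniformly over the circle of small radius $\delta$ about $z_j$, and put
\[
\mathcal E_V=\sup_{f\in C^\infty(V)}\left\{2\int f\di\nu-\frac1{2\pi}\int_V|\nabla f|^2\right\}.
\]
If some component is not neutral, then $\mathcal E_V=\infty$. Otherwise the maximizer is the Neumann potential of $\nu$. The Neumann kernel is $-\log|z-w|-\log|z-\bar w|$ in $\Half$ and $-\log|z-w|$ in $\C$. Conformal invariance and the mean value property give
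\[
\mathcal E_V=n\log(1/\delta)-2\log W_V .
\]
Restricting $f$ to $V'$ shows that $\mathcal E_{V'}\ge\mathcal E_V$. Inequality~\eqref{sinh} is the case of two opposite charges.
\end{proof}

We next relate $W$ to the determinant. Let
\[
\sigma^+=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad
\sigma^-=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad
\sigma^0=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
For further points $w_1,\dots,w_k$ put
\begin{equation}\label{defPi}
\Pi(w)=\sum_{\eta\in\{\pm1\}^k}\ \prod_{l}\frac{\eta_l\,e^{i\eta_lm(w_l)}}{i\,r_D(w_l)^{1/2}}\ \prod_{l<l'}e^{-\eta_l\eta_{l'}C_D(w_l,w_{l'})}.
\end{equation}

\begin{lemma}\label{expand}
Place $\sigma^{q_j}$ at each mark $z_j$ and $\sigma^0$ at each $w_l$. Then
\begin{equation}\label{WPi}
\WW=W(z)\,\Pi(w).
\end{equation}
If there is a chord, this is the entry in row $-q_a$ and column $q_b$, and the rest of that row is zero. Moreover, let $\Pi_0$ denote~\eqref{defPi} with no marks, and take $q_a=-1$ if there is a chord. Then
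\begin{equation}\label{sumrule}
\sum_{q\in\{\pm1\}^n}W(z;q)=\Pi_0(z_1,\dots,z_n).
\end{equation}
\end{lemma}

\begin{proof}
Expand $\det M$ along its odd columns. Each term assigns a charge $q(x_k)$ to each row, with $N$ charges of each sign, and equals
\[
(-1)^N\prod_{k:\,q(x_k)=1}(-1)^k\ \prod_k(\zeta_k)_{q(x_k)}\prod_{k<l:\ q(x_k)=q(x_l)}(x_l-x_k).
\]
Under the linear correspondence $A(\xi)\leftrightarrow\xi\otimes\xi$, the matrices $\sigma^+,\sigma^-,\sigma^0$ become
\[
-e_+\otimes e_+,\qquad e_-\otimes e_-,\qquad e_+\otimes e_-+e_-\otimes e_+ .
\]
So $z_j$ and $\bar z_j$ both have charge $q_j$, while $w_l$ and $\bar w_l$ have charges $\eta_l$ and $-\eta_l$, with a sum over $\eta_l$. After the normalization in~\eqref{det}, the modulus of a term is $W$ times the modulus of the corresponding term of $\Pi$.

It remains to collect phases. Each pair $z_j,\bar z_j$ contributes $-i$, from $\bar z_j-z_j$. Each pair $w_l,\bar w_l$ contributes $-\eta_l=-i\cdot\eta_l/i$, and its factors with the marks and with $a,b$ contribute $e^{i\eta_lm(w_l)}$. The row of $a$ contributes $-1$. All other factors combine to positive numbers. Together with $(-1)^N$, this cancels the power of $-i$ in~\eqref{det} and proves~\eqref{WPi}.

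The determinant does not change if the same $U\in SL_2(\C)$ is applied to every $\zeta_k$. This replaces $A_j$ by $UA_jU^{-1}$, $\alpha$ by $\alpha U^{-1}$, and $\beta$ by $U\beta$. Let $U$ be the rotation by $\pi/4$. It takes $\sigma^0$ to $\sigma^++\sigma^-$ and $e_+$ to $(e_++e_-)/\sqrt2$. Now apply~\eqref{WPi} before and after the rotation. In the chordal case the two values of $q_a$ contribute equally, since $W$ is unchanged when all charges are reversed. This gives~\eqref{sumrule}.
\end{proof}

\section{CLE$_4$ conditioned to go through $n$ points}

Put an arrow on each loop of $\Gamma$ by an independent fair coin toss. The arrow of the chord leaves $a$ if $q_a=-1$ and enters $a$ if $q_a=1$. Let $s_\ell=1$ if the arrow of $\ell$ agrees with its reference direction, and $s_\ell=-1$ otherwise. We write $\Pr$ for the law of this oriented configuration.

The {\em height function} $h$ is zero on the left arc and increases by $\pi$ across each arrow from left to right. Thus each loop contributes $\pm\pi$ times the indicator of its interior. The series converges as a distribution, and $h$ is a GFF with covariance $C_D$. Its mean is the function $m$ with no marks. This is the level line coupling of Schramm and Sheffield~\cite{SS} and of Miller and Sheffield; see~\cite{ASW}. The reference directions were chosen so that
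\begin{equation}\label{sign}
s_\ell=\sin\big(\text{average of the heights on the two sides of }\ell\big).
\end{equation}

We explore the configuration as follows. First trace the chord, if there is one. Then fix a dense sequence of targets in which every term occurs infinitely often, and perform one {\em round} for each term. A round is the symmetric radial SLE$_4(-2)$ process in the unexplored component containing the target, run until it completes a loop around the target. Let $\F_t$ be the filtration, $D_t$ the unexplored open set, and $\phi_t$ the conditional mean of $h$ given $\F_t$. We use the following standard properties; see~\cite{She09,SW,WW,MSW} and~\cite[Section~4]{ASW}.

\begin{itemize}
\item[(E1)] In a uniformizing coordinate a round is a continuous curve. It traces loops of $\Gamma$ one at a time, each from a root and along its arrow. These loops correspond to the excursions of $\phi_t(\text{target})$ from its initial value. The direction in which a new loop is traced is a fair coin toss, independent of $\Gamma$ and of the past. Every loop is traced in some round.
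\item[(E2)] At a stopping time, the components of $D_t$ are simply connected and contain conditionally independent oriented configurations. The remainder of a partly traced curve is the chord of its component. Components are cut off only at times when no curve is partly traced, and $\phi_t$ is then locally constant on $D_t$.
\item[(E3)] For $w$ off the explored set, $\phi_t(w)$ is continuous in $t$, and during a round it stays within $\pi$ of its initial value. Locally in time, a round can be written in the form~\eqref{loewner} with $\phi_t=\text{const}+\Im L_t$, where
\[
L_t(w)=\log\frac{g_t(w)-O_t}{g_t(w)-U_t},\qquad dL_t(w)=-\frac{dB_t}{Z_t(w)}.
\]
Here $O_t$ is the force point and $B$ is a standard Brownian motion.
\end{itemize}
While the chord is being traced we put $L_t=q_a\log Z_t$. Then again $\phi_t=\text{const}+\Im L_t$, and It\^o's formula gives $dL_t=q_a\di B_t/Z_t$. During a round the tip is a source, so the same formula holds with $q_a=-1$.

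Now fix marks. Let $N_t$ be the product, over the components of $D_t$, of the weights $W$ of these marked domains. During a round the far end of the partly traced loop must be a sink, so a component that is not neutral gets weight zero. On each component, let $m_t$ be the function $m$ of that marked domain plus the height of its left arc.

\begin{lemma}\label{ito}
Consider a time interval on which $N_t>0$ and the set of marks in the component being explored does not change. Let $J_t=q_a\sum_jq_j\Re[1/Z_t(z_j)]$, summed over these marks. Then, for $w,w'$ in this component and any continuous branch of $m_t$,
\[
dN_t=J_tN_t\di B_t,\qquad dm_t(w)=q_a\Im\frac1{Z_t(w)}\,(dB_t-J_t\di t),
\]
\[
dC_{D_t}(w,w')=-\Im\frac1{Z_t(w)}\,\Im\frac1{Z_t(w')}\di t .
\]
\end{lemma}

\begin{proof}
For any continuous driving function,~\eqref{loewner} gives
\[
\partial_t\log g_t'(z)=-\frac1{2Z_t(z)^2},\qquad
\partial_t\log\big(Z_t(z)-Z_t(w)\big)=-\frac1{2Z_t(z)Z_t(w)},
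\]
and the second formula also holds with $\bar w$ in place of $w$. The formula for $C$ follows. The same identities show that the part of $\log N_t$ not involving boundary points has derivative $-J_t^2/2$, and that the vortex part of $m_t(w)$ has derivative $-q_aJ_t\Im[1/Z_t(w)]$. Up to constants, the remaining parts are $\sum_jq_j\Re L_t(z_j)$ and $\Im L_t(w)$. Their differentials are $J_t\di B_t$ and $q_a\Im[1/Z_t(w)]\di B_t$.
\end{proof}

We now define the conditioned ensemble for given charges $q_1,\dots,q_n$. Sample $\Gamma$, and choose each $z_j$ according to the measure $\sum_\ell\mu_\ell$. These points cut the curves that contain them into arcs. Keep only the outcomes in which the arcs can be oriented so that both arrows enter each sink, both arrows leave each source, and the arrow at $a$ agrees with $q_a$. Such an orientation is unique. Multiply by $1/2$ for each loop that carries a mark, and orient the other loops by fair coin tosses. Call the resulting measure $\KK$, and let $K(dz)$ be its marginal on the marks.

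Under $\KK$ the height function is defined by the same rule as before, on the universal cover of $D\setminus\{z_1,\dots,z_n\}$. It increases by $2\pi q_j$ around $z_j$, as does $m$. Both vanish on the left arc, so $h-m$ is single-valued.

The exploration makes sense under $\KK$ until the first time $T$ at which it reaches a mark: a marked loop is traced along the arrow at its root. By (E1), the factor $1/2$ attached to this loop is the probability that the unconditioned exploration takes that direction. Hence (E2) and (L2) give the following Markov property.

\begin{itemize}
\item[(M)] On $\{t<T\}$, the measure $\KK$ is obtained by running the exploration under $\Pr$ up to the stopping time $t$, and then taking the product of the measures $\KK$ of the components of $D_t$. If $z_j$ is the first mark on a chord, then $q_j=-q_a$. On this event $\KK$ is obtained by sampling from $G_D(z_j)\di z_j\,\Pr^*_{z_j}$ up to time $T$, and then taking the measure $\KK$ of the slit domain, with the other marks and with charge $-q_a$ at the tip.
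\end{itemize}

\begin{theorem}\label{main}
The following hold in every marked domain and for every $n$.
\begin{enumerate}
\item[(i)] For all charges, $K(dz)=W(z)\di z$.
\item[(ii)] For admissible charges, write $\KK=W(z)\di z\,\QQ_z$. For almost every $z$, the field $h-m$ on $D\setminus\{z_1,\dots,z_n\}$ is, under $\QQ_z$, a centered GFF with covariance $C_D$.
\item[(iii)] For all traceless $A_1,\dots,A_n$, the sum~\eqref{defG} converges absolutely on compact sets of distinct points, and
\[
\GG(A_1,\dots,A_n;dz)=\WW(A_1,\dots,A_n;z)\di z,
\]
where $\WW$ is given by~\eqref{det}.
\end{enumerate}
\end{theorem}

Before the proof we explain its main step. The local martingale $N_t$ blows up when a curve approaches a mark, and Fatou's lemma turns this into the inequality $K\le W\di z$. A direct proof of equality would have to rule out a loss of mass, for example from curves that travel between two marks infinitely often. We use the $SL_2$ symmetry instead. The sum of $K$ over all charges is a moment of $\sum s_\ell\mu_\ell$, and this field turns out to be the renormalized sine of $h$. By~\eqref{sumrule}, the same moment is the sum of $W$ over all charges. So none of the inequalities can be strict.

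\section{Proof of Theorem~\ref{main}}

We first recall the sine of the GFF. Let $h_\eps$ be the convolution of $h$ with a smooth radial mollifier supported in the disk of radius $\eps$. Choose $k_\eps=c\,\eps^{-1/2}$ so that $\Var h_\eps(z)=\log(k_\eps^2\,r_D(z))$ whenever $\dist(z,\partial D)\ge\eps$. A {\em square} will mean a closed dyadic square contained in $D$. For a square $Q$ the limit
\[
S(Q)=\lim_{\eps\downarrow0}S_\eps(Q),\qquad S_\eps(Q)=2k_\eps\int_Q\sin h_\eps(z)\di z,
\]
exists in $L^p$ for every $p<\infty$, provided that the mean of $h$ is smooth near $Q$; see~\cite[Section~3]{JSW}. If the mean is $m$, Gaussian computations give, for disjoint squares,
\begin{equation}\label{moments}
\E\prod_lS(Q_l)=\int_{Q_1\times\dots\times Q_k}\Pi(w)\di w,\qquad \E\,S(Q)^2\le c\,\area(Q)^{3/2}.
\end{equation}
The constant is uniform over squares in a fixed compact set. Let
\[
X(Q)=\sum_{\ell\in\Gamma}s_\ell\,\mu_\ell(Q).
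\]
We use two results proved in Section~\ref{lemmas}. Proposition~\ref{upper} states that $K\le W\di z$, and Proposition~\ref{sine} states that $X(Q)=S(Q)$ almost surely under $\Pr$.

\medskip
\noindent{\em Proof of (i).}
Reversing all arrows, we may assume that $q_a=-1$. Let $Q_1,\dots,Q_n$ be disjoint squares, and average $\prod_jX(Q_j)$ over the coin tosses. Only the terms with an even number of points on every loop survive. Along each such loop there are two alternating choices of charges, each with weight $1/2$ in $K$. Along the chord there is exactly one. Therefore, by~\eqref{moments} and~\eqref{sumrule},
\[
\sum_qK(Q_1\times\dots\times Q_n;q)=\E\prod_jX(Q_j)=\E\prod_jS(Q_j)=\sum_q\int_{Q_1\times\dots\times Q_n}W(z;q)\di z .
\]
Each measure $W\di z-K$ is nonnegative, so each vanishes on $Q_1\times\dots\times Q_n$. Countably many such products cover the set of $n$-tuples of distinct points.

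\medskip
\noindent{\em Proof of (ii).}
We use induction on $n$. The case $n=0$ is the level line coupling. Let $n\ge1$ and run the exploration up to $T$, which takes finitely many rounds. For $t\le T$ put
\[
R_t=m_t-m .
\]
This is a single-valued harmonic function on $D_t$ with $R_0=0$. On each component of $D_t$, the field $h-m-R_t$ is the field $h-m$ of that component. At time $T$ each component contains fewer than $n$ marks. By (M) and the induction hypothesis,
\begin{equation}\label{atT}
\text{given }\F_T,\quad h-m-R_T\ \text{ is a centered GFF with covariance }C_{D_T}.
\end{equation}

We claim that $R_t(w)$ is continuous on $[0,T]$ for $w\in D_T$. In particular, it never jumps from one branch to another. Consider the tracing of the chord, or a single round, starting at time $s$ in a component $V$. Work in a uniformizing coordinate for $V$, and let $u$ be the vortex part of $m_s$ there.

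For $t<T$ the set explored since time $s$ avoids the marks. Either it is a slit, or each component of its complement is neutral. Hence $u$ has a bounded continuous branch $\hat u$ on the union of this set and $\partial V$ which vanishes on $\partial V$. Continue $m_t$ and $m_s$ from $\partial V$ along the explored set. The boundary values of $m_t$ obtained in this way are those of $\phi_t$, because they are determined by the explored arrows. The values of $m_s$ are $\phi_s+\hat u$. It follows that
\[
R_t(w)-R_s(w)=\phi_t(w)-\phi_s(w)-\int\hat u\di\omega_t^w,
\]
where $\omega_t^w$ is harmonic measure in $D_t$ from $w$. The right side is continuous in $t$ by (E1), (E3) and the Beurling estimate.

Near time $T$ a chord is approaching a mark $z_j$, and we use~\eqref{Winfty}. The images of $z_j$ and $\bar z_j$ converge to the image of the tip, and the three charges add up to $q_a+2q_j=-q_a$. The normalization on the left arc does not change. So $m_t(w)\to m_T(w)$, and the claim is proved.

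By (M) and part (i), for almost every $z$ the restriction of $\QQ_z$ to $\F_t\cap\{t<T\}$ has density $N_t/N_0$ with respect to $\Pr$. Apply Lemma~\ref{ito} and the Girsanov theorem between the finitely many times at which marks are cut off or a round begins. Together with the claim, this shows that under $\QQ_z$ the processes $R_t(w)$, $t\le T$, are continuous local martingales with
\[
\langle R(w),R(w')\rangle_t=C_D(w,w')-C_{D_t}(w,w'),\qquad \langle R(w)\rangle_t=\log\frac{r_D(w)}{r_{D_t}(w)}.
\]

Let $\rho$ be a smooth real function with compact support away from the marks. Under $\Pr$, the bounded martingale $\phi_t(w)$ has the same quadratic variation as above. So the chord and each round decrease $\log r_{D_t}(w)$ by at most $\pi^2$ in expectation. Events of $\Pr$-measure zero also have $\KK$-measure zero, and therefore
\[
\int|\rho(w)|\,\langle R(w)\rangle_T\di w<\infty\qquad\text{almost surely}.
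\]
Stop when the corresponding integral at time $t$ reaches a large value, and use the stochastic Fubini theorem. We find that $(R_t,\rho)$ is a continuous local martingale with quadratic variation $(\rho,C_D\rho)-(\rho,C_{D_t}\rho)$. Hence
\[
\exp\big\{i(R_t,\rho)-\tfrac12(\rho,C_{D_t}\rho)\big\},\qquad t\le T,
\]
is a bounded martingale. With~\eqref{atT} this gives
\[
\QQ_z\big[e^{i(h-m,\rho)}\big]=e^{-(\rho,C_D\rho)/2}.
\]

\medskip
\noindent{\em Proof of (iii).}
The variable $X(Q)=S(Q)$ has all moments. By Jensen's and Khintchine's inequalities, so do $\mu_\gamma(Q)$ and $\sum_\ell\mu_\ell(Q)^2$. A loop that contributes to~\eqref{defG} carries a set $I$ of at least two points, and
\[
\sum_\ell\prod_{j\in I}\mu_\ell(Q_j)\le\prod_{j\in I}\Big(\sum_\ell\mu_\ell(Q_j)^2\Big)^{1/2}.
\]
This gives absolute convergence.

By multilinearity it suffices to place $\sigma^{q_j}$ at points $z_j$ and $\sigma^0$ at points $w_l$. Let all these points range over disjoint squares, with $w_l\in Q_l$. Write out the matrix products in~\eqref{defG} as sums over an index $s=\pm$ on each arc, and read $s$ as an arrow along or against the reference direction. Then $\sigma^+$ forces a sink, $\sigma^-$ forces a source, and $\sigma^0$ contributes the factor $s$. Thus the relevant entry of $\GG$ is
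\begin{equation}\label{GK}
\KK\Big[\prod_lX(Q_l);\,dz\Big],
\end{equation}
where in $X$ each arc of a marked curve is counted with its own sign.

We show that $X(Q_l)=S(Q_l)$ under $\KK$ as well. Fix a sequence $\eps\downarrow0$ along which $S_\eps(Q)\to X(Q)$ almost surely under $\Pr$, for all squares $Q$. Almost surely this remains true after reversing the arrows of any finite set of curves. Under $\KK$, subdivide $Q_l$ into squares so small that a disk around each one meets at most one marked arc. Given such a disk, orient each marked curve consistently, following the arrow of that arc on the curve which contains it. On the disk, the new height function has the same jumps and the same parity as $h$. The two therefore differ by a constant in $2\pi\Z$. Neither $S_\eps$ nor $X$ of the small square has changed, which proves the assertion.

By parts (i) and (ii) and by~\eqref{moments}, the measure~\eqref{GK} equals
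\[
W(z)\di z\int_{Q_1\times\dots\times Q_k}\Pi(w)\di w .
\]
Lemma~\ref{expand} completes the proof. \qed

\subsection{Some lemmas about SLE$_4$ and CLE$_4$}\label{lemmas}

It remains to prove the two propositions used above. Nothing in this section relies on Theorem~\ref{main}.

\begin{lemma}\label{super}
For fixed marks, $N_t$ is a nonnegative supermartingale under $\Pr$ throughout the exploration. At the end of the chord, $\liminf N_t\ge W_{D\setminus\gamma}$.
\end{lemma}

\begin{proof}
Almost surely no mark is hit. By Lemma~\ref{ito}, $N_t$ is a nonnegative local martingale except at the times $\tau$ when marks are cut off, a round ends, or the chord ends. By Fatou's lemma it suffices to show that $\liminf_{t\uparrow\tau}N_t\ge N_\tau$.

No curve is partly traced at time $\tau$, so $N_\tau=W_{D_\tau}$. We may assume that every component of $D_\tau$ is neutral. Just before $\tau$,
\[
N_t=W_{D_t}\exp\Big\{\sum_jq_j\Re L_t(z_j)\Big\}.
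\]
Here $W_{D_t}$ is the weight without a chord, and the sum is over the marks in the component being explored. On each component of $D_\tau$, the harmonic function $\phi_t$ converges locally uniformly to a constant. Hence $\Re L_t(z_i)-\Re L_t(z_j)\to0$ for marks in the same component, and by neutrality the exponential tends to $1$. Finally $W_{D_t}\ge W_{D_\tau}$ by Lemma~\ref{mono}.
\end{proof}

\begin{proposition}\label{upper}
In every marked domain, $K(dz)\le W(z)\di z$.
\end{proposition}

\begin{proof}
We use induction on $n$; both sides equal $1$ when $n=0$. We may assume that the charges are admissible. Suppose first that there is a chord. We claim that
\begin{equation}\label{chordineq}
K(dz;\text{ the chord carries a mark})\le\big(W(z)-\E[W_{D\setminus\gamma}(z)]\big)\di z .
\end{equation}

Stop the chord at the first time $\tau$ at which $r_{D_t}(z_j)=\eps$ for some $j$, or at time $1/\eps$ if that is earlier. Let $E_j$ be the event that $z_j$ is the only mark with radius $\eps$ at time $\tau$, and $E_0$ the event that there is no such mark. By Lemma~\ref{ito} and the definition of $\Pr^*_{z_j}$,
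\[
W\ge\E[N_\tau]\ge\E[N_\tau;E_0]+\sum_{j:\,q_j=-q_a}G_D(z_j)\,\E^*_{z_j}\left[\frac{N_\tau}{G_\tau(z_j)};E_j\right].
\]
Let $\eps\downarrow0$. Under $\Pr$, the event $E_0$ eventually holds and $\liminf N_\tau\ge W_{D\setminus\gamma}$. Under $\Pr^*_{z_j}$, the curve reaches $z_j$ without meeting another mark, so $E_j$ eventually holds and $Z_\tau(z_j)\to0$.

Since $q_aq_j=-1$, the factors of~\eqref{Winfty} that involve $z_j$ alone give exactly $G_\tau(z_j)$. For $i\ne j$, the factor joining $z_i$ to $z_j$ merges with $|Z_\tau(z_i)|^{q_aq_i}$ to give $|Z_T(z_i)|^{-q_aq_i}$. Thus $N_\tau/G_\tau(z_j)$ converges to the weight $W'_j$ of the other marks in the slit domain, with charge $-q_a$ at the tip. Fatou's lemma gives
\[
W\ge\E[W_{D\setminus\gamma}]+\sum_{j:\,q_j=-q_a}G_D(z_j)\,\E^*_{z_j}[W'_j].
\]
By (M) and the induction hypothesis, this implies~\eqref{chordineq}.

Now take any marked domain and fix $\delta>0$. In each round, finitely many excursions of $\phi_t(\text{target})$ reach size $\delta$. For each of them take the time interval from the moment it reaches that size to its end. Add the interval during which the chord is traced, and list these disjoint intervals in order as $[\sigma_k,\sigma_k']$.

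Let $H_k$ be the event that the first mark is reached during the $k$th interval. At time $\sigma_k$, apply~\eqref{chordineq} in the component being explored. On $H_k$ the other components contain fewer than $n$ marks, so the induction hypothesis applies to them. By (M),
\[
K(dz;H_k)\le\E[N_{\sigma_k}-N_{\sigma'_k}]\di z .
\]
By Lemma~\ref{super}, the right sides sum to at most $N_0\di z=W\di z$. Natural length has no atoms, so $\KK$-almost everywhere the first mark reached is not the root of its loop. Hence $\bigcup_kH_k$ occurs for all sufficiently small $\delta$, and Fatou's lemma finishes the proof.
\end{proof}

\begin{lemma}\label{chord}
Suppose that there is a chord and $q_a=-1$. Then $\E[S(Q)\mid\Gamma]=\mu_\gamma(Q)$ for every square $Q$. If there is no chord, then $\E[S(Q)\mid\Gamma]=0$.
\end{lemma}

\begin{proof}
Suppose that the disk of radius $\eps$ about $z$ does not meet the chord. Given $\Gamma$, the variable $h_\eps(z)$ is then symmetric about a multiple of $\pi$, so its sine has mean zero. This proves the second assertion. It also shows that
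\begin{equation}\label{support}
\E[S(Q)\mid\Gamma]=\E[S(Y)\mid\Gamma],
\end{equation}
where $Y$ is the union of the subsquares of $Q$ of a given size that meet $\gamma$.

We first show that this variable depends only on $\gamma$. Given $\gamma$, the variables $h_\eps(z)$ are Gaussian, with variances $v(z)$ and covariances $c(z,w)\ge0$ obtained by mollifying $C_{D\setminus\gamma}$. Whatever their means,
\[
\big|\Cov\big(\sin h_\eps(z),\sin h_\eps(w)\mid\gamma\big)\big|\le e^{-(v(z)+v(w))/2}\,\big(e^{c(z,w)}-1\big).
\]
Let $d(z)=\max\{\eps,\dist(z,\gamma\cup\partial D)\}$. Then $k_\eps e^{-v(z)/2}\le c_1d(z)^{-1/2}$. Jensen's inequality,~\eqref{sinh} and the Koebe one-quarter theorem give
\[
e^{c(z,w)}-1\le2\sinh c(z,w)\le c_2\,\frac{\sqrt{d(z)\,d(w)}}{|z-w|}.
\]
Consequently $\Var(S(Y)\mid\gamma)\le c_3\area(Y)^{3/2}$. The area tends to zero with the size of the subsquares. By~\eqref{support},
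\[
\E[S(Q)\mid\Gamma]=\E[S(Q)\mid\gamma]=:\nu(Q).
\]

The density of $\E[S_\eps\mid\gamma]$ is $2k_\eps e^{-v(z)/2}\sin\theta(z)$, where $\theta(z)\in[0,\pi]$ is the conditional mean of $h_\eps(z)$. This density is nonnegative, so $\nu$ extends to a random measure. It is carried by $\gamma$ and has intensity $G_D(z)\di z$. By the second moment bound in~\eqref{moments} it has no atoms.

Next we show that the restriction of $\nu$ to $\gamma_t$ is $\F_t$-measurable. Let $Q$ be at distance $\delta>0$ from $\gamma[t,\infty)$, and let $\eps$ be much smaller than $\delta$. On $Q$ the density vanishes unless $z$ is within $\eps$ of $\gamma_t$, and $\theta(z)$ is then determined by $\gamma_t$. By the maximum principle and~\eqref{sinh}, replacing $D\setminus\gamma$ by $D\setminus\gamma_t$ changes $v(z)$ by $O(\eps^{1/2}/\delta)$. So, on the event that $Q$ misses $\gamma[t,\infty)$, the variable $\nu(Q)$ agrees with an $\F_t$-measurable one. For $s<t$, cover any compact part of $\gamma_s$ by smaller and smaller squares. Eventually they all miss $\gamma[t,\infty)$, which gives the measurability on $\gamma_s$. Now let $s\uparrow t$.

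We finish with the uniqueness argument of~\cite{LS}. For squares $Q'$ in $D\setminus\gamma_t$, the Markov property gives $\E[\nu(Q')\mid\F_t]=\int_{Q'}G_t$. Therefore
\[
\E[\nu(Q)\mid\F_t]=\nu(Q\cap\gamma_t)+\int_QG_t(z)\di z .
\]
By (L1) the same identity holds for $\mu_\gamma$. So $\nu(Q\cap\gamma_t)-\mu_\gamma(Q\cap\gamma_t)$ is a continuous martingale of finite variation that starts at zero, and it vanishes.
\end{proof}

\begin{proposition}\label{sine}
Under $\Pr$, for every square $Q$, the series $X(Q)$ converges in $L^2$ and equals $S(Q)$.
\end{proposition}

\begin{proof}
By symmetry assume that $q_a=-1$. Condition on $\Gamma$ and expand $S(Q)$ in the orthonormal basis of finite products of the signs $s_\ell$. Reversing a loop that misses the disk of radius $\eps$ about $z$ changes $h_\eps(z)$ by $0$ or $\pm2\pi$. So $\sin h_\eps(z)$ depends only on the signs of the loops that meet this disk. Two distinct loops are at positive distance from each other. Letting $\eps\downarrow0$, we see that every coefficient of order two or more vanishes. By Lemma~\ref{chord},
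\begin{equation}\label{walsh}
S(Q)=\mu_\gamma(Q)+\sum_{\text{loops }\ell}s_\ell\,\nu_\ell(Q)\qquad\text{in }L^2,
\end{equation}
where the first term is absent if there is no chord. The coefficient $\nu_\ell(Q)$ is determined by $\Gamma$, is additive in $Q$, and vanishes if $Q$ misses $\ell$. We must show that it equals $\mu_\ell(Q)$.

Stop the exploration at one of the times $\sigma_k$ from the proof of Proposition~\ref{upper}, when a loop $\ell$ is partly traced. Let $Q'$ be a square in the component being explored. The completed curves miss $Q'$, and the unexplored signs are fair. So~\eqref{walsh} gives
\[
\E[S(Q')\mid\F_{\sigma_k},\Gamma]=s_\ell\,\nu_\ell(Q').
\]
On the other hand, the remainder of $\ell$ is the chord of this component. There $h$ is the height function of a marked domain plus a multiple of $\pi$. By Lemma~\ref{chord} and~\eqref{sign}, the same conditional expectation equals $s_\ell\,\mu_\ell(Q')$.

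As $\delta\downarrow0$, the part of $\ell$ traced before the stopping time shrinks to the root. A square that does not contain the root can then be subdivided into finitely many squares that either miss $\ell$ or lie in the component being explored. Hence $\nu_\ell=\mu_\ell$ on every such square.

At most four subsquares of $Q$ of each size contain the root. Their $\mu_\ell$-measure tends to zero with their size. So does their $\nu_\ell$-value, because by~\eqref{moments} the sum of $\E\sum_\ell\nu_\ell(Q')^2$ over the subsquares $Q'$ of side $2^{-k}$ is $O(2^{-k})$. Thus $\nu_\ell(Q)=\mu_\ell(Q)$.
\end{proof}

\end{document}
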